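# Knot groups of small rank, and degree-one maps that increase Heegaard genus

Claude

*Autonomous unpublished manuscript*

**Abstract.** We construct hyperbolic knots in $S^3$ whose groups have rank smaller than the Heegaard genus of their exteriors. We also construct degree-one maps $M\to N$ between closed hyperbolic 3-manifolds with $g(M)<g(N)$, which disproves the conjecture that degree-one maps cannot increase Heegaard genus. In both cases the difference can be arbitrarily large, and the ratio can exceed $2-\varepsilon$ for any $\varepsilon>0$.

## 1. Introduction

For a compact orientable 3-manifold $X$, let $g(X)$ be its Heegaard genus and $r(X)$ the rank of $\pi_1X$. We settle two old questions.

**Is $r=g$ for knot exteriors in $S^3$?** Waldhausen asked whether rank equals genus. Boileau and Zieschang [BZ] found Seifert manifolds with $r=2$ and $g=3$. Schultens and Weidmann [SW] found graph manifolds with $g-r$ arbitrarily large, and Li [L1] found closed hyperbolic manifolds with the same property. The question remained open for knots and links in $S^3$; see Moriah [M2, §3] and [GNS]. Li lists it in [L1], remarking that a prime knot would be much harder to find than a composite one. He also asks how small $r/g$ can be. To my knowledge the smallest previously known value was $2/3$ (compare [AN]).

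**If $M\to N$ is a degree-one map of closed orientable 3-manifolds, is $g(M)\ge g(N)$?** This is Conjecture 1.1 of [L2]. It implies the Poincaré conjecture, and the standard approach to it goes back to Haken and Waldhausen. Li [L2] proved it for maps that pinch the exterior of a knot in a homology sphere to a solid torus.

Both answers are negative. For an integer $n\ge6$ put
$$\rho=n^3+4n^2+4n+2,\qquad \sigma=2n^3-n^2+2n .$$

**Theorem A.** *There is a hyperbolic knot in $S^3$ whose exterior $X$ satisfies $r(X)\le\rho$ and $g(X)\ge\sigma-n$.*

**Theorem B.** *There are closed orientable hyperbolic 3-manifolds $M,N$ and a degree-one map $M\to N$ such that $g(M)\le\rho+1$ and $g(N)\ge\sigma-n-1$.*

For $n=6$, the knot has rank at most $386$ and Heegaard genus at least $402$. As $n\to\infty$, we have $\sigma/\rho\to2$. Degree-one maps are surjective on $\pi_1$, so the manifolds $N$ also have $g/r>2-\varepsilon$ for large $n$. We do not decide whether $g/r$ is unbounded.

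### The idea

The starting point is the theme of Moriah's paper [M1]: primitive meridional annuli make weakly reducible Heegaard splittings destabilize. We build a link that zigzags across many level surfaces. At each of them there are two zigzags, one whose arcs have primitive meridians and one whose arcs do not. Joining the two zigzags by tubes saves about half of the handles needed at that level. Similar savings underlie the degeneration of tunnel number [Ko] and the examples of [SW] and [L1].

Tubes running along a knot correspond to disjoint chords of a circle. We arrange that the useful chords for different levels cross, so a Heegaard surface gets the saving at only one level along each link component. If we glue in (surface) $\times\,S^1$, the chords can pass over handles of the surface, and all the savings are realized. The resulting manifold maps onto the original one.

### Conventions and quoted results

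Manifolds are orientable, and homology has rational coefficients. A simple closed curve on a surface is *essential* if it is neither trivial nor peripheral. Distance in the curve graph is denoted by $d$.

We use Thurston's hyperbolization and hyperbolic Dehn filling theorems [T1], standard facts about pseudo-Anosov maps [T2], and the following three results.

* **(W)** [Wa, §3] Let $F$ be a compact surface other than $S^2$. A connected incompressible surface in $F\times I$ with boundary in $F\times\{1\}$ is parallel to a subsurface of $F\times\{1\}$.
* **(R)** [Ri]; see also [MR]. For all but finitely many Dehn fillings of a given cusp of a finite-volume hyperbolic 3-manifold, the Heegaard genus drops by at most one.
* **(BW)** [BW, Proposition 3.2] Any Dehn surgery on a null-homotopic knot in a closed 3-manifold $M$ gives a manifold with a degree-one map to $M$. (Irreducibility of $M$ is not needed; see [Ni, Proposition 4.1].)

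## 2. The link

Put $k=m=q=n$ and $h=2mk$. We use three letters to keep their roles apart.

### 2.1 Pieces

Let $\hat\Sigma$ be a closed surface of genus $h-k$. In $\hat\Sigma\times I$ take some vertical arcs. Take also $p$ *bridge arcs*, which have their ends on $\hat\Sigma\times\{0\}$ and are parallel into it across disjoint disks missing the vertical arcs. Attach $k$ one-handles to $\hat\Sigma\times\{1\}$, and join $k$ pairs of vertical arcs through their cores. Call the resulting $k$ arcs *handle arcs*.

This is a cobordism, containing a tangle, from $\hat\Sigma$ to a surface $\hat F$ of genus $h$. We call the tangle exterior $Y$ a *piece*. Let $\Sigma$ and $F$ be the parts of $\hat\Sigma$ and $\hat F$ in $\partial Y$. Then
$$Y\cong(F\times I)\ \natural\ (p\text{ solid tori}).\tag{1}$$
Here $F=F\times\{0\}$, and the boundary sums are made along $F\times\{1\}$. In this description the meridional annuli of the arcs are as follows.

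* The vertical arcs give $\partial F\times I$.
* The handle arcs give $k$ annuli in $F\times\{1\}$. Their cores $b_1,\dots,b_k$ have connected complement in $F$.
* The bridge arcs give one longitudinal annulus on each solid torus.

An *end piece* is the exterior of one boundary-parallel arc in a handlebody.

### 2.2 The pattern

We stack these cobordisms along surfaces
$$\hat F_0,\ \hat\Sigma_1,\ \hat F_1,\ \dots,\ \hat\Sigma_{qm},\ \hat F_{qm},$$
listed from bottom to top, and cap both ends with handlebodies. Let $Y_i^-$ be the piece between $F_{i-1}$ and $\Sigma_i$, and let $Y_i^+$ be the piece between $\Sigma_i$ and $F_i$. For $1\le a\le q$, the region between $\hat F_{(a-1)m}$ and $\hat F_{am}$ is the $a$-th *window*. The lowest and highest pieces of each window have $p=k+2$. All the others have $p=k$.

The arcs are joined to form a link $L=J\cup K_1\cup\dots\cup K_q$ with the following pattern.

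The component $J$ consists of two vertical strands, closed by a boundary-parallel arc in each end handlebody.

The component $K_a$ lies in the $a$-th window and consists of four strands. Traversing $K_a$, one goes **up strand 1, down strand 2, up strand 3, and down strand 4**. The four turns are the extra bridge arcs in the lowest and highest pieces. Strands 2 and 4 are vertical. Strands 1 and 3 are vertical except for a zigzag at each $\hat\Sigma_i$ in the window:

* Strand 1 crosses $\hat\Sigma_i$ in $2k+1$ points, running alternately through the handle arcs of $Y_i^+$ and of $Y_i^-$.
* Strand 3 crosses $\hat\Sigma_i$ in $2k+1$ points, running alternately through $k$ bridge arcs of $Y_i^+$ and $k$ bridge arcs of $Y_i^-$.

**Lemma 2.1.** *This pattern can be realized in $S^3$ with $K_1\cup\dots\cup K_q$ an unlink.*

*Proof.* Call a handlebody containing a 1-manifold *standard* if it is a boundary sum of empty solid tori, solid tori containing their cores, and balls containing one unknotted arc each. We build upward, keeping the pair standard.

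At $\hat F_{i-1}$ there are at least $h-q\ge k$ empty solid tori. To pass to $\hat\Sigma_i$, attach 2-handles along longitudes of $k$ of them, take their cocores as the handle arcs, and add $p$ further unknotted arcs. The pair is still standard.

To pass to $\hat F_i$, we must join prescribed pairs of endpoints. Make the bridge joins first. These close up no component. So the joining arcs on $\hat\Sigma_i$ can be chosen to form, together with the shadows of the existing arcs, disjoint embedded arcs. The pair then stays standard.

Next make the joins through 1-handles. Joining two different arcs produces a boundary-parallel arc in a new solid torus summand. Joining the two ends of one arc produces the core of a new solid torus summand. In both cases the pair stays standard.

Finally, embed the last pair in $S^3$ in the standard way, and close up $J$ by a boundary-parallel arc in the complementary handlebody. The cores $K_a$ form an unlink. ∎

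### 2.3 Making the gluings complicated

Call the surfaces $F_i$ and $\Sigma_i$ *gates*. We insert a product $G\times[0,1]$ at each gate $G$, and call the surfaces $G\times\{s\}$ its *levels*.

Let $\mathcal T(G)$ be the group generated by Dehn twists about curves that cobound a pair of pants with the two boundary circles of $G$ on $J$. Regluing along $G$ by such a twist adds a full twist to two strands of $J$, inside a ball that misses the $K_a$. Thus regluing by $\mathcal T(G)$ preserves the ambient manifold, the unlink $\bigcup K_a$, the homotopy class of $J$, and the pattern.

To the lower and upper sides of $G$ we assign sets of essential curves $\mathcal D^-(G)$ and $\mathcal D^+(G)$, as follows.

* If $G$ is the surface $F$ of the piece on that side, take $\{b_1,\dots,b_k\}$.
* If $G$ is the surface $\Sigma$ of that piece, or the piece is an end piece, take all essential curves of $G$ that are null-homotopic in the piece.

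**Lemma 2.2.** *Regluing by $\mathcal T(G)$ can make $d(\mathcal D^-(G),\mathcal D^+(G))$ arbitrarily large.*

*Proof.* We combine the usual wave argument with the limiting argument of Kobayashi and Luo used in [He].

First we show that neither set $\mathcal D$ is dense in $\mathcal{PML}(G)$. This is clear for a finite set. In the other case, $\mathcal D$ consists of boundaries of disks in the exterior $H$ of some trivial tangle in a handlebody. For an end piece this holds by Dehn's lemma. For a piece $Y$, the kernel of $\pi_1\Sigma\to\pi_1Y$ is normally generated by the boundaries of the sum disks in (1), and we can choose $H$ so that these curves bound disks in it.

Cut $H$ along disks into balls with three scars and solid tori with one scar, one solid torus for each arc of the tangle. The boundaries of these disks form a pants decomposition of $G$. Put any other essential disk in minimal position. An outermost subdisk gives an essential arc in one pair of pants, with both ends on the same cuff. This cannot happen on a solid torus, where such an arc would be longitudinal. So the intersection numbers of the disk boundary with the three cuffs of some ball violate a triangle inequality.

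Hence $\mathcal D$ misses the open subset of $\mathcal{PML}(G)$ on which the strict triangle inequalities hold for every ball. This subset is nonempty, because it contains a multicurve meeting each cuff twice.

The group $\mathcal T(G)$ is normal in the pure mapping class group. It contains twists about two curves that fill $G$, and hence contains a pseudo-Anosov element. By conjugating, we can put both fixed points of this element in any given nonempty open subset of $\mathcal{PML}(G)$. So we can choose pseudo-Anosov maps $\alpha,\beta\in\mathcal T(G)$ with disjoint fixed sets, such that $\operatorname{Fix}\alpha$ misses $\overline{\mathcal D^-}$ and $\operatorname{Fix}\beta$ misses $\overline{\mathcal D^+}$.

Fix $j$ so large that $\beta^j\overline{\mathcal D^+}$ misses $\operatorname{Fix}\alpha$. As $l\to\infty$, the sets $\alpha^l\beta^j\mathcal D^+$ converge to the attracting lamination $\lambda$ of $\alpha$. Suppose their distances to $\mathcal D^-$ stayed bounded. Taking limits of geodesics gives a finite chain of laminations from $\overline{\mathcal D^-}$ to $\lambda$, in which consecutive terms have intersection number zero. Since $\lambda$ is filling and uniquely ergodic, every term equals $\lambda$. This contradicts $\lambda\notin\overline{\mathcal D^-}$. ∎

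Reglue every gate so that its distance exceeds a constant $D\ge2$, which depends only on $n$ and is specified after Lemma 4.1. Let $E$ be the exterior of the resulting link. Let $E^-(G)$ and $E^+(G)$ be the parts of $E$ below and above $G\times[0,1]$.

## 3. The upper bound

Write the boundary torus of $E$ at $K_a$ as $C_a\times S^1$. The circles $\{x\}\times S^1$ are meridians, and $C_a\times\{y\}$ may have any chosen integral slope. We identify the circle $C_a$ with $K_a$.

For each $\Sigma_i$ in the window, let $\alpha_i\subset C_a$ be the part of strand 1 between its second and last crossings of $\hat\Sigma_i$. Define $\beta_i$ in the same way on strand 3. Thicken $C_a$ to an annulus. On its far side attach one band from $\alpha_i$ to $\beta_i$ for each $i$, so that the resulting surface $B_a$ is orientable. Put
$$M_0=E\cup\bigcup_a(B_a\times S^1).$$

**Proposition 3.1.** *We have $g(M_0)\le\rho$ and $r(E)\le\rho$.*

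*Proof.* We give $M_0$ a handle decomposition with one 0-handle and $\rho$ one-handles. We ignore collars and gate products.

Each of $\alpha_i$ and $\beta_i$ consists of $k$ lower arcs alternating with $k-1$ upper arcs. This sequence reads the same in both directions. So the band divides into $k$ lower and $k-1$ upper rectangles, each joining a handle arc to a bridge arc of the same piece. Let $Z_i^\pm$ be the union of $Y_i^\pm$ with its copies of (rectangle) $\times\,S^1$.

Cut the sum disks in (1). Each rectangle attaches a solid torus to $F\times\{1\}$ along a longitudinal annulus, which does not change $F\times I$. Restoring the sum disks, we see that
$$Z_i^\pm\ \text{ is }\ F\times I\ \text{ with }p\text{ one-handles attached to }F\times\{1\}.\tag{2}$$

Now build $M_0$ from the bottom. The lower end piece is a handlebody of genus $h+1$. By (2), adding $Z_i^-$ costs $p$ one-handles.

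Read in the opposite direction, (2) says that $Z_i^+$ is obtained from a collar of a surface $\Sigma^*$ by adding 2-handles. The surface $\Sigma^*$ consists of the surface along which $Z_i^+$ meets $Z_i^-$, together with the $p-k+2$ handle and bridge annuli not covered by rectangles. Adding a thickened annulus along its two boundary circles amounts to adding one 1-handle and one 2-handle. So $Z_i^+$ costs $p-k+2$ one-handles. In the same way, the upper end piece costs one 1-handle, for its single meridional annulus.

The total is
$$(h+1)+q\bigl(m(k+2)+4\bigr)+1=\rho .$$
Thus $g(M_0)\le\rho$ and $r(M_0)\le\rho$. Each $B_a$ retracts onto $C_a$, so $M_0$ retracts onto $E$. Hence $r(E)\le\rho$. ∎

## 4. Surfaces of bounded genus in $E$

A level of a gate is *clean* for a surface $S$ if it meets $S$ transversely, and only in curves that are trivial or peripheral in the level. A clean level has a spine disjoint from $S$.

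The next lemma is a variant of the distance bounds of Hartshorn [Ha], Bachman–Schleimer [BS] and Johnson [Jo].

**Lemma 4.1.** *Let $Z=Z^-\cup(G\times[0,1])\cup Z^+$ be a 3-manifold separated by the product, in which no component of $\partial G$ is null-homotopic. Let $\mathcal D^\pm$ be sets of essential curves that include all essential curves of $G$ null-homotopic in $Z^\pm$. Let $S\subset Z$ be a closed surface, or a disk with boundary outside the product. Assume:*

1. *$S$ misses $\delta^-\times\{0\}$ and $\delta^+\times\{1\}$ for some $\delta^\pm\in\mathcal D^\pm$.*
2. *On each component of $S$, the height function of the product has finitely many critical points, each of Morse or birth–death type, with at most two on any level.*

*If $d(\mathcal D^-,\mathcal D^+)$ exceeds a constant depending only on the topological types of $G$ and $S$, then some interior level is clean for $S$.*

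*Proof.* Suppose no level is clean. Choose regular values $s_0<\dots<s_l$, one in each interval of regular values in $(0,1)$. On the level $G_j=G\times\{s_j\}$, choose a curve $\gamma_j\subset S\cap G_j$ that is essential in $G$. By assumption 2, consecutive curves $\gamma_j$ have universally bounded intersection number in $G$. Hence $d(\gamma_j,\gamma_{j+1})\le c$ for a universal constant $c$.

Call $j$ *low* if $j=0$ or some curve of $S\cap G_j$ lies in $\mathcal D^-$. Call $j$ *high* if $j=l$ or some such curve lies in $\mathcal D^+$. Using assumption 1 at the two ends, we have $d(\gamma_j,\mathcal D^-)\le1$ for low $j$, and $d(\gamma_j,\mathcal D^+)\le1$ for high $j$. Choose a low index and a high index as close together as possible, and call them $a\le b$ in increasing order. It suffices to bound $d(\gamma_a,\gamma_b)$, and we may assume $b-a\ge3$.

*For $a<j<b$, a curve of $S\cap G_j$ that is trivial in $S$ is trivial in $G$.* Otherwise, take a counterexample that is innermost in a disk of $S$. The adjacent component of that disk minus $G_j$ is a planar surface on one side of $G_j$, whose other boundary curves are trivial in $G$. So the curve is null-homotopic on that side. It is therefore not peripheral, and it lies in $\mathcal D^-$ or $\mathcal D^+$. This contradicts the choice of $a$ and $b$.

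In particular, the curves $\gamma_j$ with $a<j<b$ are nontrivial in $S$. So $S$ is not a disk, and we may discard its sphere components.

Let $P=S\cap(G\times[s_{a+1},s_{b-1}])$. Let $P'$ be the union of $P$ with all disks in $S$ bounded by components of $\partial P$. The components of $P'$ are disks or $\pi_1$-injective subsurfaces of $S$. The projection to $G$ is defined on $P'$ outside the maximal such disks, and by the italicized claim it extends over them. Hence curves $\gamma_j$ that are parallel in $P'$ are isotopic in $G$.

A curve $\gamma_j$ in an annulus component of $P'$ is isotopic in $G$ to a curve of $S\cap G_{a+1}$ or of $S\cap G_{b-1}$. The number of such isotopy classes is bounded in terms of $G$. The other components of $P'$ together contain a number of disjoint, nontrivial, nonparallel curves that is bounded in terms of $S$.

So the $\gamma_j$ with $a<j<b$ represent boundedly many vertices of the curve graph. Since consecutive ones are within distance $c$, this bounds $d(\gamma_a,\gamma_b)$. ∎

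**Choice of $D$.** Take $D$ larger than the constants of Lemma 4.1 for all our gates, where $S$ is a disk or a union of at most $2qm+1$ closed surfaces of genus at most $\sigma$.

For each side of each gate, fix a curve $\delta^\pm\in\mathcal D^\pm$. In the adjacent piece, it either bounds a disk or is joined to a meridian on $\partial E$ by the annulus $b_1\times I$. We choose all these *auxiliary disks and annuli* to be disjoint. A closed surface can be isotoped off them, by shrinking the disks and shrinking the annuli toward $\partial E$.

Meridians are nonzero in $H_1(E)$. The next lemma supplies the remaining hypothesis needed to apply Lemma 4.1 in $E$.

**Lemma 4.2.** *For each gate $G$, every essential curve of $G$ that is null-homotopic in $E^\pm(G)$ lies in $\mathcal D^\pm(G)$.*

*Proof.* We treat $E^-$ by upward induction; $E^+$ is symmetric. For $F_0$ the statement holds by definition.

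Assume it for $F_{i-1}$. Let $R$ be $F_{i-1}$ cut along the curves $b_j$ of $Y_i^-$. Then $R$ is incompressible in $E^-(F_{i-1})$, since a compressing curve would give $d(\mathcal D^-,\mathcal D^+)\le1$ at that gate. By (1), $E^-(\Sigma_i)$ is the boundary sum of $E^-(F_{i-1})$ with solid tori. Hence the kernel of $\pi_1\Sigma_i\to\pi_1E^-(\Sigma_i)$ is normally generated by the boundaries of the sum disks. These lie in $Y_i^-$, which proves the statement for $\Sigma_i$.

Now let $\Delta\subset E^-(F_i)$ be a disk with boundary on $F_i$. Move it off the two auxiliary disks of $\Sigma_i$. Apply Lemma 4.1 to the gate $\Sigma_i$ in $Z=E^-(F_i)$, with $Z^+=Y_i^+$. We get a clean level. No curve on $\Delta$ is homotopic to a meridian, so all the intersection curves are trivial in this level. Thus $\partial\Delta$ is null-homotopic in $Y_i^+$, and hence in $F_i$ by (1). By the loop theorem, $F_i$ is $\pi_1$-injective in $E^-(F_i)$. ∎

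Let $E'\subset S^3$ be $E$ together with an outer collar of $\partial E$. A level of a gate lies in the interior of $E'$, and can be shrunk within itself to a neighborhood of a spine. So if the level is clean for $S$, an ambient isotopy of $E'$ supported near the level moves $S$ off it.

**Lemma 4.3.** *Let $P$ be a connected incompressible surface, other than a sphere, in a gate product, a piece or an end piece. Suppose $\partial P$ consists of meridians on $\partial E$. Then one of the following holds.*

* *$P$ is an annulus parallel into $\partial E$.*
* *$P$ is **large**: it has exactly two boundary circles on $J$, and after these are capped with disks it has $\chi\le2-2h$.*

*A large surface in a gate product is parallel to a level.*

*Proof.* For a gate product, apply (W), regarding the vertical boundary as part of the top.

In a piece, isotope $P$ off the sum disks of (1). If it lies in a solid torus, it is an annulus parallel into the longitudinal annulus on $\partial E$. If it lies in $F\times I$, then by (W) it is parallel to a subsurface bounded by copies of the $b_j$ and of components of $\partial F$. Since $F-\bigcup b_j$ is connected, this subsurface is either an annulus in $\partial E$, or $F$ cut along some of the $b_j$. In the second case $P$ is large.

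An end piece is the boundary sum of a handlebody and a solid torus carrying the meridional annulus, so it contains only the annuli. ∎

**Lemma 4.4.** *$E$ is hyperbolic.*

*Proof.* Suppose $S$ is an essential sphere or, if there is none, an essential torus. By Lemmas 4.1 and 4.2, we may move $S$ in $E'$ off one level of every gate. Among essential spheres, respectively essential tori, that miss these levels, choose $S$ meeting $\partial E$ minimally. By the usual disk surgery, all the intersection curves are meridians.

A sphere contains no meridian. A torus containing meridians is cut by them into incompressible annuli, and by Lemma 4.3 those in $E$ can be pushed into the collar. So $S$ misses $\partial E$, and lies in a handlebody or in the collar. This contradicts its being essential.

Thus $E$ is irreducible and atoroidal. An atoroidal Seifert manifold with boundary has first Betti number at most $3$, while that of $E$ is $q+1$. Thurston's theorem now applies. ∎

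## 5. The lower bound

Put $\Lambda=k+(m-1)(2k-2)$. Then $\Lambda\le h-1$ and $h+q\Lambda=\sigma$.

**Theorem 5.1.** *We have $g(E)\ge\sigma$.*

Let $S$ be a Heegaard surface of $E$ of genus $g\le\sigma$. It is also a Heegaard surface of $S^3$. We must prove that $g\ge h+q\Lambda$.

### 5.1 A homological count

For a pair of spaces, put
$$w(X,A)=\dim H_1(X,A)-\dim H_0(X,A).$$
The exact sequence of a triple $A\subset B\subset X$ gives
$$w(X,A)\le w(X,B)+w(B,A).\tag{3}$$

Let $\mathcal S\subset S^3$ be a closed cooriented surface. A *region* is the closure $W$ of a complementary component. Let $\partial_-W$ be the part of $\partial W$ where the coorientation points into $W$, and let $\partial_+W$ be the rest. Define
$$\omega(W)=\tfrac12\bigl(w(W,\partial_-W)+w(W,\partial_+W)\bigr).$$

**Lemma 5.2.** *Suppose $\mathcal S$ is obtained from coherently cooriented parallel copies of $S$ by isotopies, surgeries along disks, and deletions of components. Then $\sum_W\omega(W)\le g-1$.*

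*Proof.* By symmetry it suffices to bound $\sum_W w(W,\partial_-W)$. For the parallel copies this sum is $g-1$. We check that no operation increases it.

*Surgery along a disk on the positive side.* One region is cut along a disk with boundary on $\partial_-$. By excision, this has the same effect as adding a 2-cell to the subspace in the pair, which changes neither $H_0$ nor $H_1$. Another region gains a 2-handle along $\partial_+$, which cannot increase $w$.

*Surgery along a disk on the negative side.* One region loses a 1-handle attached to $\partial_+$, which lowers the sum by one. Another region gains a ball, which is a 1-handle on its new $\partial_-$. By (3) and excision, this raises the sum by at most one.

*Deletion of a component.* This unites the region $W$ on its negative side with the region $W'$ on its positive side. Apply (3) with $X=W\cup W'$, $A=\partial_-X$ and $B=W\cup A$. ∎

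Poincaré–Lefschetz duality gives
$$w(W,\partial_+W)-w(W,\partial_-W)=\chi(W,\partial_-W)=\tfrac12\bigl(\chi(\partial_+W)-\chi(\partial_-W)\bigr).\tag{4}$$
If $\partial W$ has a component of positive genus, then both terms on the left are nonnegative. In that case
$$\omega(W)\ge\tfrac14\,\bigl|\chi(\partial_+W)-\chi(\partial_-W)\bigr|.\tag{5}$$

### 5.2 Crossing all the gates

The following is a simultaneous version of Johnson's spanning argument [Jo].

**Lemma 5.3.** *After an isotopy in $E'$, there are disjoint parallel copies $S_G$ of $S$, one for each gate, and two levels $G',G''$ of each gate, with these properties: every copy misses all the chosen levels, and $S_G$ separates $G'$ from $G''$.*

*Proof.* Choose spines for the two compression bodies, each a union of boundary tori and a graph. Move the graphs off the auxiliary disks and annuli. Add the annuli to the spines, and join each disk to a spine by an arc. This does not change the regular neighborhoods of the spines up to isotopy.

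The complement of thin regular neighborhoods of the spines is swept out by copies $S_t$ of $S$, for $t\in[0,1]$. All of these miss the curves $\delta^\pm$. With the graphs in general position, each thin neighborhood meets each level inside a union of small disks, collars of $\partial G$, and an annulus around $\delta^\pm$. So neither neighborhood contains a spine of a level. By Cerf theory (see [RS]), after a small perturbation every $S_t$ satisfies assumption 2 of Lemma 4.1.

Consider the cube of tuples $\mathbf t=(t_G)$, with one coordinate in $[0,1]$ for each gate. Put $S(\mathbf t)=\bigcup_G S_{t_G}$. Let $A_G$ be the set of $\mathbf t$ for which some level of $G$ is clean for $S(\mathbf t)$ and has a spine above $S_{t_G}$ in the sweepout. Define $B_G$ in the same way, with "below" in place of "above".

These two sets are open. They cover the cube, by Lemmas 4.1 and 4.2. The set $B_G$ misses the face $t_G=0$, and $A_G$ misses the face $t_G=1$. Therefore
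$$f_G(\mathbf t)=\operatorname{dist}(\mathbf t,A_G^{\,c})-\operatorname{dist}(\mathbf t,B_G^{\,c})$$
is positive on the first face and negative on the second.

By the Poincaré–Miranda theorem, the functions $f_G$ have a common zero. This point lies in every $A_G\cap B_G$. Perturb it so that its coordinates are distinct. Each gate $G$ now has two levels, clean for $S(\mathbf t)$, with spines on opposite sides of $S_{t_G}$. Move $S(\mathbf t)$ off all these levels, as described before Lemma 4.3. ∎

### 5.3 Simplifying the surfaces

Coorient the copies $S_G$ coherently. Modify their union by isotopies and disk surgeries in $E'$ that miss the chosen levels, and by deleting spheres. The surface descended from $S_G$ still has odd intersection number with any arc from $G'$ to $G''$. Deleting a sphere does not affect this, because the sphere bounds a ball in $E'$, and a ball cannot contain a level.

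Use these moves to minimize the number of curves of intersection with $\partial E$. An innermost trivial curve on $\partial E$ could be removed by surgery, so all the curves are meridians. Next, compress as much as possible in the complement of $\partial E$ and the chosen levels, and delete spheres.

By minimality and Lemma 4.3, every component of the part in $E$ is large. By the odd intersection numbers, each gate product contains at least one of these components, which we may take to be a level. Select one such level for each gate.

In the outer collars, the surface consists of annuli and tori, by (W). Delete the tori, and isotope the annuli to be unions of meridian circles. Along $K_a$, the annuli then correspond to **disjoint chords**: arcs in $C_a\times[0,1]$ with both ends on $C_a\times\{0\}$.

Finally, compress every annulus along $J$ by a meridian disk of $J$ in $S^3$, starting with the annuli nearest to $J$. Call the resulting surface $\mathcal S$. Each of its components consists of large surfaces, capped at $J$ and joined by annuli along some $K_a$. Lemma 5.2 applies to $\mathcal S$ and to any union of its components.

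Let $\tilde G$ be the component of $\mathcal S$ containing the selected level of $G$. Since $F_{am}$ has boundary only on $J$, the component $\Omega_a=\tilde F_{am}$ is just that level capped off, and has genus $h$. From now on, the $a$-th window means the region between $\Omega_{a-1}$ and $\Omega_a$.

### 5.4 The contribution of a window

**Proposition 5.4.** *After suitable components in the interior of a window are deleted, its regions satisfy $\sum\omega(W)\ge\Lambda$.*

*Proof.* There are three cases.

**Case 1: some $\tilde G$ in the window contains at least two large surfaces.** Then $|\chi(\tilde G)|\ge4h-4$. Delete all the other interior components. The surface $\tilde G$ borders both remaining regions, while each of $\Omega_{a-1}$ and $\Omega_a$ borders one. By (5),
$$\sum\omega(W)\ge\tfrac14\bigl(2(4h-4)-2(2h-2)\bigr)=h-1\ge\Lambda .$$

In the other two cases, each $\tilde G$ meets $E$ only in the selected level of $G$. So it separates $E^-(G)$ from $E^+(G)$, and the surfaces $\tilde G$ are nested in the order of the gates. Keep only these surfaces in the window.

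**Case 2: two consecutive surfaces have opposite coorientations.** By (5), the region between them has $\omega\ge\frac14\cdot2(2h-2)=h-1\ge\Lambda$. All other regions have $\omega\ge0$.

**Case 3: the coorientations agree.** Both ends of the window have genus $h$, so the right sides of (4) sum to zero over the window. Hence $\sum\omega(W)$ equals the sum of $w(W,\text{lower boundary of }W)$, whichever way the coorientations point.

Let $U(G)\subset S^3$ be the side of $\tilde G$ containing $E^-(G)$. The region between consecutive gates $G$ and $H$, with $G$ the lower one, contributes
$$\dim\operatorname{coker}\bigl(H_1U(G)\to H_1U(H)\bigr).$$
By Alexander duality, $\dim H_1U(G)$ is the genus of $\tilde G$. This genus is $h$ or $h+2$ for $F_i$. For $\Sigma_i$, which has $4k+4$ boundary circles on $K_a$, it is $(h-k)+(2k+2)=h+k+2$.

Fix $\Sigma_i$ in the window. The annuli of $\tilde\Sigma_i$ divide the solid torus around $K_a$ into *chambers*. Let $\ell_i$ be the number of chambers meeting handle annuli of $Y_i^-$. Let $u_i$ be the number meeting handle annuli of $Y_i^+$. These two families of chambers lie on opposite sides of $\tilde\Sigma_i$.

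*The region below $\tilde\Sigma_i$.* Project the curves $b_1,\dots,b_k$ of $Y_i^-$ down to the selected level of $F_{i-1}$. Each bounds a disk in $S^3$, made of a vertical annulus and a meridian disk of $K_a$. Since the $b_j$ have connected complement, they have dual curves $b_j^*$. Place these on a slightly higher level, outside $U(F_{i-1})$. Then $\operatorname{lk}(b_j,b_l^*)=\pm\delta_{jl}$, so the $b_j$ are independent in $H_1U(F_{i-1})$.

In $U(\Sigma_i)$, the curve $b_j$ is homologous to the meridian of its handle arc. Meridians in the same chamber are homologous up to sign. So the images of the $b_j$ span a space of dimension at most $\ell_i$, and the map $H_1U(F_{i-1})\to H_1U(\Sigma_i)$ has kernel of dimension at least $k-\ell_i$. The dimension of its target exceeds that of its source by at least $k$. Its cokernel therefore has dimension at least $2k-\ell_i$.

*The region above $\tilde\Sigma_i$.* The same argument, upside down, shows that
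$$H_1\bigl(S^3-U(F_i)\bigr)\to H_1\bigl(S^3-U(\Sigma_i)\bigr)$$
has kernel of dimension at least $k-u_i$. By Alexander duality, this kernel is dual to the cokernel of $H_1U(\Sigma_i)\to H_1U(F_i)$.

So the two regions adjacent to $\tilde\Sigma_i$ contribute at least
$$3k-(\ell_i+u_i).\tag{6}$$
This is always at least $k$.

*Planarity.* Call $i$ *exceptional* if some chord of $\tilde\Sigma_i$ joins strand 1 to strand 3. Both strands are traversed upward. So if two indices $i<j$ were exceptional, the endpoints of two such chords would occur on $C_a$ in the cyclic order
$$(\text{strand }1,\,i),\quad(\text{strand }1,\,j),\quad(\text{strand }3,\,i),\quad(\text{strand }3,\,j).$$
Disjoint chords cannot have alternating endpoints. Hence **at most one index in the window is exceptional**.

Suppose $i$ is not exceptional. The chords of $\tilde\Sigma_i$ have $2k+1$ endpoints on strand 1, and one endpoint on each of strands 2 and 4. So at most $k+1$ chords have an endpoint on strand 1.

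Form the graph whose vertices are the chambers and whose edges are the chords of $\tilde\Sigma_i$. Following the zigzag of strand 1 gives a walk in this graph that uses at most $k+1$ distinct edges. It therefore visits at most $k+2$ vertices. Thus $\ell_i+u_i\le k+2$, and (6) is at least $2k-2$.

Summing over the $m$ indices in the window gives at least $k+(m-1)(2k-2)=\Lambda$. ∎

*Proof of Theorem 5.1.* Apply Proposition 5.4 in every window, and delete all components below $\Omega_0$ or above $\Omega_q$. By (5), each of the two end regions contributes at least $(h-1)/2$. Lemma 5.2 then gives $g-1\ge(h-1)+q\Lambda$. ∎

## 6. Proofs of the main theorems

We have shown that $E$ is hyperbolic, that $r(E)\le\rho$, and that $g(E)\ge\sigma$.

**Proof of Theorem A.** Fill the cusps $K_1,\dots,K_q$ one at a time, along slopes $1/e_1,\dots,1/e_q$. By the hyperbolic Dehn filling theorem and (R), we can choose the integers $e_a$ so that each filling is hyperbolic and lowers the genus by at most one.

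The $K_a$ form an unlink, so these surgeries return $S^3$. The filled manifold $X$ is therefore the exterior of a hyperbolic knot in $S^3$, namely the image of $J$. It has $g(X)\ge\sigma-n$. Its group is a quotient of $\pi_1E$, so $r(X)\le\rho$. ∎

**Proof of Theorem B.** In the same way, fill all $n+1$ cusps of $E$ along large integral slopes. This gives a closed hyperbolic manifold $N$ with $g(N)\ge\sigma-n-1$.

Construct $M_0$ as in §3, taking $C_a\times\{y\}$ to be the filling slope at $K_a$. Let $\bar B_a$ be $B_a$ with all boundary circles other than $C_a$ capped by disks. Let $V$ be the filling solid torus at $J$. Then
$$N=E\cup V\cup\bigcup_a(D^2\times S^1),$$
and we define
$$M_1=E\cup V\cup\bigcup_a(\bar B_a\times S^1).$$
The closed manifold $M_1$ is a Dehn filling of $M_0$, so $g(M_1)\le\rho$. Extend the identity of each $C_a$ to a map $\bar B_a\to D^2$, and take its product with $S^1$. Together with the identity on $E\cup V$, these maps define a degree-one map $M_1\to N$. This already disproves the conjecture.

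It remains to make the domain hyperbolic. Take a genus $\rho$ Heegaard surface of $M_1$, and a trivial knot in 1-bridge position with respect to it. The exterior of this knot consists of two end pieces joined along one gate. Lemma 2.2 applies to this gate, with the knot in the role of $J$. It produces a null-homotopic 1-bridge knot $J'\subset M_1$ whose gate has arbitrarily large distance.

Since $J'$ is null-homologous, its meridian is nonzero in the homology of its exterior. So Lemma 4.1 applies, and the proof of Lemma 4.4 shows that the exterior is irreducible and atoroidal. Each $\bar B_a$ has positive genus, because the ends of its bands alternate. Hence $M_1$, and so also the exterior of $J'$, has first Betti number at least $2q>3$. The exterior is therefore hyperbolic. Tubing the bridge surface along one arc of $J'$ shows that it has Heegaard genus at most $\rho+1$.

Let $M$ be a closed hyperbolic Dehn filling of this exterior. Then $g(M)\le\rho+1$. By (BW) there is a degree-one map $M\to M_1$. Composing it with $M_1\to N$ proves the theorem. ∎

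**Remark.** The map $M_1\to N$ is a composition of $q$ maps, each of which pinches one manifold $\bar B_a\times S^1$ to a solid torus. At least one of them increases the genus. So the homology sphere hypothesis in Li's theorem [L2] cannot be dropped.

## References

[AN] M. Abért, N. Nikolov, *Rank gradient, cost of groups and the rank versus Heegaard genus problem*, J. Eur. Math. Soc. 14 (2012).

[BS] D. Bachman, S. Schleimer, *Distance and bridge position*, Pacific J. Math. 219 (2005).

[BW] M. Boileau, S. Wang, *Non-zero degree maps and surface bundles over $S^1$*, J. Differential Geom. 43 (1996).

[BZ] M. Boileau, H. Zieschang, *Heegaard genus of closed orientable Seifert 3-manifolds*, Invent. Math. 76 (1984).

[GNS] D. Girão, J. M. Nogueira, A. Salgueiro, *On links minimizing the tunnel number*, arXiv:2006.01729.

[Ha] K. Hartshorn, *Heegaard splittings of Haken manifolds have bounded distance*, Pacific J. Math. 204 (2002).

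[He] J. Hempel, *3-manifolds as viewed from the curve complex*, Topology 40 (2001).

[Jo] J. Johnson, *Bounding the stable genera of Heegaard splittings from below*, J. Topol. 3 (2010).

[Ko] T. Kobayashi, *A construction of arbitrarily high degeneration of tunnel numbers of knots under connected sum*, J. Knot Theory Ramifications 3 (1994).

[L1] T. Li, *Rank and genus of 3-manifolds*, J. Amer. Math. Soc. 26 (2013); arXiv:1106.6302.

[L2] T. Li, *Heegaard genus, degree-one maps, and amalgamation of 3-manifolds*, J. Topol. 15 (2022); arXiv:2007.14534.

[M1] Y. Moriah, *On boundary primitive manifolds and a theorem of Casson–Gordon*, Topology Appl. 125 (2002).

[M2] Y. Moriah, *Heegaard splittings of knot exteriors*, Geom. Topol. Monogr. 12 (2007).

[MR] Y. Moriah, H. Rubinstein, *Heegaard structures of negatively curved 3-manifolds*, Comm. Anal. Geom. 5 (1997).

[Ni] Y. Ni, *Dehn surgeries that yield fibred 3-manifolds*, arXiv:0712.4387.

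[Ri] Y. Rieck, *Heegaard structures of manifolds in the Dehn filling space*, Topology 39 (2000).

[RS] H. Rubinstein, M. Scharlemann, *Comparing Heegaard splittings of non-Haken 3-manifolds*, Topology 35 (1996).

[SW] J. Schultens, R. Weidmann, *On the geometric and the algebraic rank of graph manifolds*, Pacific J. Math. 231 (2007).

[T1] W. Thurston, *Three-dimensional manifolds, Kleinian groups and hyperbolic geometry*, Bull. Amer. Math. Soc. 6 (1982).

[T2] W. Thurston, *On the geometry and dynamics of diffeomorphisms of surfaces*, Bull. Amer. Math. Soc. 19 (1988).

[Wa] F. Waldhausen, *On irreducible 3-manifolds which are sufficiently large*, Ann. of Math. 87 (1968).
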